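\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\def\TT{\mathcal T}\def\LL{\mathcal L}\def\PP{\mathcal P}\def\FF{\mathcal F}
\def\SRF{\mathrm{SRF}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Super-resolution of dense clusters of point sources in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recovery of a signal $F=\sum_{j=1}^p a_j\delta_{x_j}$ on the $d$-dimensional torus from its Fourier coefficients in $\{-\Omega,\dots,\Omega\}^d$, each known up to an adversarial error $\epsilon$. The amplitudes are real and random. The $p\asymp\Omega^d$ nodes are independent with intensity $\Omega^d\rho$, which may exceed the Nyquist density by an arbitrary factor on parts of the torus. Assuming that the unknowns are fewer than the measurements by a fixed proportion, we determine the exact exponential order of the minimax error for this nonlinear, off-grid problem. A source at $x$ can be recovered with error $\epsilon\exp(\Omega|u(x)|+o(\Omega))$, and no better, where $u$ solves an obstacle problem for the complex Monge--Amp\`ere operator with right-hand side $(d+1)\rho$. This holds up to the sharp noise level $\exp(-\Omega\max|u|)$. For a uniform cluster with super-resolution factor $\SRF$, the noise is amplified by $(c\,\SRF)^k$, where $c\asymp1$ and $k=(d!\,(d+1)p)^{1/d}$; the worst-case exponent is $2p-1$. We also obtain the exact exponential rate of the smallest singular value of the corresponding multivariate Vandermonde matrix.
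\end{abstract}
\maketitle

\section{Introduction}

\subsection{Super-resolution of sparse signals}
Let $\T=(\R/\Z)^d$, and consider a spike train and its spectrum,
\begin{equation}\label{eq:signal}
F=\sum_{j=1}^p a_j\delta_{x_j},\qquad \widehat F(k)=\sum_{j=1}^p a_je^{-2\pi i k\cdot x_j},\qquad x_j\in\T,\ a_j\in\R .
\end{equation}
We call $\Phi$ \emph{admissible data} for $F$ if
\begin{equation}\label{eq:noise}
|\Phi(k)-\widehat F(k)|\le\epsilon,\qquad k\in\{-\Omega,\dots,\Omega\}^d .
\end{equation}
The task is to estimate the nodes $x_j$ and the amplitudes $a_j$ from $\Phi$. Two quantities describe its difficulty: the factor by which the best algorithm amplifies $\epsilon$, and the largest $\epsilon$ for which this linear estimate remains valid.

\subsection{Rayleigh limit and dense clusters}
The interesting case is that of a cluster whose spacing $\Delta$ is below the Rayleigh length $1/\Omega$, so that $\SRF=(\Omega\Delta)^{-1}>1$. In dimension one, following the on-grid results of Donoho \cite{Don} and of Demanet and Nguyen \cite{DeN}, Batenkov, Goldman and Yomdin \cite{BGY} found both quantities for an off-grid cluster of $p$ nodes. The noise is amplified by $\SRF^{2p-1}$ in the amplitudes and by $\SRF^{2p-2}/\Omega$ in the nodes, provided that $\epsilon\lesssim\SRF^{1-2p}$. The implied constants depend on the number of nodes.

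Images have dimension two or three and contain many sources. The worst-case exponent is then still $2p-1$, because the sources may be collinear \cite{LZ,DB}. This says little about a typical crowded region. Diab and Batenkov \cite{DB} give evidence that random clusters are more stable, and they leave the off-grid problem for future work. We solve it here, at the exponential scale, for large random configurations.

\subsection{Main contributions}
We draw $p\sim\Omega^d\int\rho$ nodes independently from a density proportional to a bounded function $\rho$. The signal may have several clusters of any shape, together with a sparse background. We assume that $(d+1)\int\rho<2^d$, which says that there are fewer real unknowns than real measurements. The signal is random, but the noise is chosen by an adversary who knows it.

The answer is expressed through one function $u\le0$ on $\T$. It is the restriction of a plurisubharmonic function whose Monge--Amp\`ere measure is carried by $\T$, is at least $(d+1)\rho$, and equals $(d+1)\rho$ where $u<0$. Let $\gamma=\max|u|$. We prove the following.
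\begin{enumerate}
\item If $\epsilon\le e^{-s\Omega}$ with $s>\gamma$, then with high probability all sources are recovered, and the $j$-th one has error at most $\epsilon\,e^{\Omega|u(x_j)|+o(\Omega)}$. No algorithm improves this exponent on a positive proportion of the sources.
\item For $\epsilon=e^{-s\Omega}$ and any $s>0$, the minimax error is $e^{-\Omega\max(s-\gamma,0)+o(\Omega)}$.
\item For a uniform cluster, $e^{\gamma\Omega}=(c\,\SRF)^{k}$, where $c$ lies between two constants depending only on $d$, and
\[
k=\bigl(d!\,(d+1)\,p\bigr)^{1/d}.
\]
Thus $k=2p$ on the line, in agreement with \cite{BGY} to leading order. In the plane $k=\sqrt{6p}$, and in space $k=(24p)^{1/3}$.
\item The same obstacle problem, with $\rho$ in place of $(d+1)\rho$, gives the exponential rate of the smallest singular value of the Vandermonde matrix of the nodes.
\end{enumerate}

\subsection{Related work and discussion}
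For $d=1$, clustered Vandermonde matrices are studied in \cite{LL,BG}, and the optimal stability scaling of ESPRIT is proved in \cite{HL}. Exponential rates for large Fourier submatrices appear in work of Barnett \cite{Bar} and of Shah and Urschel \cite{SU}, the latter using logarithmic potentials. Our obstacle problem is a several-variable analogue of Rakhmanov's constrained equilibrium problem \cite{Rak}.

For $d\ge2$, the influence of the geometry on the singular values is studied in \cite{KN,Li,DB}. In particular, \cite{DB} finds the power of $\SRF$ in every singular value for clusters of fixed size. These results concern the linear problem with known nodes. To our knowledge, no exact exponential rate was known in the sub-Rayleigh regime for $d\ge2$, even for that problem. The exponent $k$ above is the one suggested by the Alexander--Hirschowitz theorem \cite{AH} and by generic identifiability \cite{COV}. Those theorems are algebraic and give no stability estimates.

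Our main external tools are the Berman--Boucksom theorems on volumes of balls of polynomials \cite{BB} and Vu's solution of the Monge--Amp\`ere equation on real submanifolds \cite{Vu}. Step 2 of Proposition \ref{prop:most} is the variational argument of \cite{BBW}. Determinants at independent random points are the subject of a conjectural formula of Berman \cite{Ber}, who also uses sub-mean inequalities in this setting \cite{Ber2}. Lemma \ref{lem:hermite}(ii) is a quantitative form of a standard step in Castelnuovo--Mumford regularity. The trace arguments go back to Landau \cite{Lan}, Appendix \ref{app:small} uses the sample compression idea from learning theory, and Subsection \ref{sub:global} plays the role of Terracini's lemma.

The results have limitations. The amplitudes are real (signed or positive), and subexponential factors are not determined. As in \cite{BGY}, the optimal algorithm searches a prior class for a signal consistent with the data. Our class depends on $\rho$, and we make no claim about running time. For $s\le\gamma$ we show only that the error is not exponentially small.

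\subsection{Organization of the paper}
Section \ref{sec:main} states the results and Section \ref{sec:profile} constructs $u$. The upper bound is proved in Section \ref{sec:upper} and the lower bound in Section \ref{sec:lower}. The appendices contain two lemmas and the computation for a uniform cluster.

\section{Minimax bounds for dense clusters}\label{sec:main}

\subsection{Notation and preliminaries}
The integer $\Omega$ tends to infinity, and ``w.h.p.'' means with probability tending to one. Let $\PP_p$ be the set of signals \eqref{eq:signal} with $p$ nodes. An \emph{algorithm} is an arbitrary map $\mathfrak f$ from data to $\PP_p$.

\begin{definition}[Random signal]\label{def:model}
Fix a bounded function $\rho\ge0$ on $\T$ with $\int\rho>0$, and a bounded probability density supported in $\{a\in\R:m\le|a|\le M\}$, where $m>0$. Assume that both have bounded variation. Let $p=(1+o(1))\Omega^d\int\rho$. The nodes of $F$ have density $\rho/\int\rho$, the amplitudes have the given density, and all of them are independent. We write $X=\{x_1,\dots,x_p\}$.
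\end{definition}

On $(\C/\Z)^d$ put $H(z)=2\pi\sum_i|\operatorname{Im}z_i|$. The coordinates $e^{2\pi iz_i}$ embed $(\C/\Z)^d$ in $(\mathbb P^1)^d$. Let $\LL$ be the class of plurisubharmonic functions $w$ for which $w-H$ extends continuously to $(\mathbb P^1)^d$. Put
\[
\MA(w)=\tfrac1{d!}(dd^cw)^d,\qquad dd^c=\tfrac i\pi\partial\bar\partial .
\]
This measure has mass $2^d$, and $\MA(H)=2^d\,dx$, where $dx$ is Lebesgue measure on $\T$.

\begin{definition}[Amplification profile]\label{def:profile}
Let $\sigma\ge0$ be bounded, with $0<\int\sigma<2^d$. Its \emph{profile} $u[\sigma]$ is the function $u\in\LL$ such that $\MA(u)=f\,dx$ for a bounded $f$ on $\T$, and
\[
u\le0\ \text{ on }\T,\qquad f\ge\sigma,\qquad f=\sigma\ \text{ a.e. on }\{u<0\}.
\]
We put $\gamma[\sigma]=\max_{\supp\sigma}|u|$.
\end{definition}

Proposition \ref{prop:profile} shows that the profile exists and is unique, that $\gamma[\sigma]=\max_\T|u|$, and that $\gamma[\sigma]=0$ exactly when $\sigma\le2^d$ a.e.

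\subsection{Estimates of the minimax error}
Except in Theorem \ref{thm:vander}, we assume that $(d+1)\int\rho<2^d$ and write
\[
\sigma=(d+1)\rho,\qquad u=u[\sigma],\qquad\gamma=\gamma[\sigma].
\]

\begin{theorem}[Upper bound]\label{thm:upper}
Let $s>\gamma$ and $\delta>0$. There are deterministic sets $U_\Omega\subset\PP_p$ such that w.h.p. $F\in U_\Omega$ and the following holds. If $\epsilon\le e^{-s\Omega}$ and $F'\in U_\Omega$ satisfies $|\widehat F-\widehat{F'}|\le2\epsilon$ on $\{-\Omega,\dots,\Omega\}^d$, then, after relabelling,
\[
|x_j-x_j'|+|a_j-a_j'|\le\epsilon\,e^{(|u(x_j)|+\delta)\Omega},\qquad j=1,\dots,p .
\]
\end{theorem}

Hence this accuracy is attained by any algorithm that returns an element of $U_\Omega$ for which the data are admissible.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $\delta>0$, and let $\epsilon=\epsilon_\Omega>0$ and the algorithms $\mathfrak f=\mathfrak f_\Omega$ be arbitrary. Put
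\[
\varrho(x)=\min(\epsilon,e^{-\gamma\Omega})\,e^{(|u(x)|-\delta)\Omega}.
\]
W.h.p. the following holds for all but $o(p)$ indices $j$. There are admissible data $\Phi$ such that no node of $\mathfrak f(\Phi)$ is within $\varrho(x_j)$ of $x_j$. There are also admissible data $\Phi$ such that no amplitude of $\mathfrak f(\Phi)$ is within $\varrho(x_j)$ of $a_j$.
\end{theorem}

Let $\|F-F'\|$ be the minimum over labellings of $\max_j(|x_j-x_j'|+|a_j-a_j'|)$. The minimax error over typical signals is
\[
\mathcal E(\epsilon,\Omega)=\inf_{U:\ \Pr(F\in U)\ge1/2}\ \inf_{\mathfrak f}\ \sup_{G\in U}\ \sup_{\Phi\text{ admissible for }G}\|G-\mathfrak f(\Phi)\| .
\]

\begin{theorem}\label{thm:minimax}
For every $s>0$,
\[
\lim_{\Omega\to\infty}\frac1\Omega\log\mathcal E(e^{-s\Omega},\Omega)=-\max(s-\gamma,0).
\]
\end{theorem}

\begin{proof}
For $s>\gamma$ the upper bound follows from Theorem \ref{thm:upper}, with $U$ the set of signals satisfying its conclusion. For $s\le\gamma$ it is trivial. For the lower bound, note that w.h.p. a positive proportion of the nodes satisfy $|u(x_j)|\ge\gamma-\delta$. Every $U$ of probability at least $1/2$ therefore contains a signal with such a node to which Theorem \ref{thm:lower} applies.
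\end{proof}

\begin{theorem}[Uniform cluster]\label{thm:cluster}
Let $\rho$ be constant on a cube of side $h$ and zero elsewhere. Put $\nu=(d!\,(d+1)\int\rho)^{1/d}$ and $\SRF=(\int\rho)^{1/d}/h$. There is a constant $C_d$ such that, if $\nu\le1/4$ and $\SRF\ge C_d$, then
\[
|\gamma-\nu\log\SRF|\le C_d\,\nu .
\]
\end{theorem}

Here $\SRF\sim(\Omega\Delta)^{-1}$, where $\Delta=hp^{-1/d}$ is the mean spacing, and $\nu\Omega\sim(d!\,(d+1)p)^{1/d}$. This gives item (3) of the introduction.

\begin{theorem}[Vandermonde matrices]\label{thm:vander}
Assume only that $\int\rho<2^d$. Let $V_\Omega=(e^{2\pi ik\cdot x_j})$, where $k\in\{-\Omega,\dots,\Omega\}^d$ and $j\le p$. Then $\Omega^{-1}\log\sigma_{\min}(V_\Omega)\to-\gamma[\rho]$ in probability.
\end{theorem}

\section{The amplification profile}\label{sec:profile}

Let $\TT_D$ be the space of real trigonometric polynomials with frequencies in $[-D,D]^d$. The complexification of $\TT_\Omega$ is the space of sections of $L^{\Omega}$, where $L=\mathcal O(2,\dots,2)$ on $(\mathbb P^1)^d$, and $\LL$ is the class of continuous plurisubharmonic weights on $L$. We use the following known facts.

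\smallskip\noindent\textbf{(P1)} For bounded $f\ge0$ with $\int f=2^d$ there is a unique $w_f\in\LL$ with $\MA(w_f)=f\,dx$ and $\max_\T w_f=0$ \cite[Theorem 1.1]{Vu}. The measures $f\,dx$ with $f\le C$ satisfy the estimates of \cite[\S1]{Vu} with common constants, so the a priori estimates of \cite{DDG,DiN} bound the H\"older norms of $w_f-H$ uniformly. Since $\MA$ is continuous under uniform convergence, the map $f\mapsto w_f$ is continuous on $\{f\le C\}$ from the weak$^*$ topology to the uniform one.

\smallskip\noindent\textbf{(P2)} Let $w_1,w_2$ be plurisubharmonic, with $w_i-H$ bounded. The comparison principle states that $\int_{\{w_1<w_2\}}\MA(w_2)\le\int_{\{w_1<w_2\}}\MA(w_1)$. The domination principle states that $w_2\le w_1$ everywhere if this holds $\MA(w_1)$-a.e. Moreover $\int(w_1-w_2)(\MA(w_2)-\MA(w_1))\ge0$, with equality only if $w_1-w_2$ is constant. See \cite{BB,Blo,GZ}.

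\smallskip\noindent\textbf{(P3)} For $\phi\in C(\T)$, let $G_\Omega(\phi)$ be the determinant of the form $\int P^2e^{-2\Omega\phi}dx$ on $\TT_\Omega$ in an $L^2(dx)$-orthonormal basis. Then the limit
\[
\FF(\phi)=-\lim\tfrac12\Omega^{-d-1}\log G_\Omega(\phi)
\]
exists. If $w\in\LL$ and $\MA(w)$ is carried by $\T$, then $\frac d{dt}\FF(w+tg)|_{t=0}=\int g\,\MA(w)$ for all $g\in C(\T)$. These are Theorems A(ii) and B of \cite{BB}. The Bernstein--Markov hypothesis there is Lemma \ref{lem:bern} below, and $w$ is its own equilibrium weight by the domination principle.

\begin{proposition}\label{prop:profile}
The profile $u=u[\sigma]$ exists and is unique. It satisfies $H-\gamma[\sigma]\le u\le H$, and $\gamma[\sigma]=0$ if and only if $\sigma\le2^d$ a.e. Moreover, the functions
\[
u_\kappa=(1+\kappa)\,u[(1+\kappa)^{-d}\sigma]
\]
converge to $u$ uniformly on $\T$ as $\kappa\to0$.
\end{proposition}

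\begin{proof}
Fix $C_0>\max(2\|\sigma\|_\infty,2^d)$ and let $\mathcal D=\{f:\sigma\le f\le C_0,\ \int f=2^d\}$. This set is convex and weak$^*$ compact, and $\int w_fg\,dx$ is jointly continuous on $\mathcal D\times\mathcal D$ by (P1). By the Kakutani--Fan fixed point theorem, some $f\in\mathcal D$ maximizes $g\mapsto\int w_fg\,dx$ over $\mathcal D$. Hence there is a constant $c$ such that $f=C_0$ a.e. on $\{w_f>c\}$ and $f=\sigma$ a.e. on $\{w_f<c\}$. Put $u=w_f-c$. Comparison with $H$ gives
\[
C_0|\T\cap\{u>0\}|\le2^d|\T\cap\{u>0\}|,
\]
so $u\le0$ on $\T$ and $u$ is a profile. Every profile vanishes somewhere on $\T$, because $\int f>\int\sigma$.

If $u_1,u_2$ are profiles with densities $f_1,f_2$, then
\[
\int(u_1-u_2)(f_2-f_1)=\int u_1(f_2-\sigma)+\int u_2(f_1-\sigma)\le0 .
\]
By (P2) and the normalization, $u_1=u_2$. The bounds $H-\gamma[\sigma]\le u\le H$ follow from the domination principle. So $\gamma[\sigma]=0$ forces $u=H$ and $\sigma\le2^d$. Conversely, $H$ is the profile when $\sigma\le2^d$.

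For $t$ near $1$ the densities of $u[t\sigma]$ are bounded by $C_0$. By (P1), any weak$^*$ limit $f$ of them as $t\to1$ satisfies $f\ge\sigma$ and $\int w_f(f-\sigma)=0$. Thus $w_f=u$, which proves the convergence.
\end{proof}

\section{Upper bounds}\label{sec:upper}

\subsection{Overview of the proof}
The linearized problem is dual to Hermite interpolation, that is, to prescribing the value and the gradient of a polynomial in $\TT_\Omega$ at every node. This interpolation is exponentially ill-conditioned. We show that the weight $e^{-\Omega u}$ removes the exponential factor.

\begin{enumerate}
\item In Subsection \ref{sub:most} we construct a configuration with nearly maximal confluent Vandermonde determinant. It is distributed according to $\MA(u)$, and a random perturbation barely decreases its determinant. This gives interpolation at almost all of the random nodes.
\item In Subsection \ref{sub:all} a small amount of spare bandwidth takes care of the remaining nodes.
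\item Local stability follows in Subsection \ref{sub:local}. In Subsection \ref{sub:global} we use the randomness of the amplitudes to exclude distant signals that fit the data.
\end{enumerate}

\subsection{Weighted Hermite interpolation}
For $v\in C(\T)$ put $\|P\|_v=\sup_\T|P|e^{-\Omega v}$. For a functional $G$ on $\TT_\Omega$, such as a signal, let $\|G\|_v^*$ be the dual norm. If $v\le0$, then
\begin{equation}\label{eq:dual}
\max_k|\widehat G(k)|\le\|G\|_0^*,\qquad\|G\|_v^*\le(2\Omega+1)^d\max_k|\widehat G(k)|,
\end{equation}
where $k$ ranges over $\{-\Omega,\dots,\Omega\}^d$. The letter $B$ denotes quantities of size $e^{o(\Omega)}$, which may depend on $v$ and may change from line to line. In Lemmas \ref{lem:bern} and \ref{lem:hermite} one can take $B=\Omega^{O(1)}$ when $v=0$.

\begin{lemma}\label{lem:bern}
If $P\in\TT_{3\Omega}$ and $|\alpha|\le2$, then $\|\partial^\alpha P\|_v\le B\|Pe^{-\Omega v}\|_{L^2}\le B\|P\|_v$.
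\end{lemma}

\begin{proof}
Given $\zeta>0$, choose a positive trigonometric polynomial $\psi$ with $|\log\psi+v|\le\zeta$. Then $\psi^\Omega P$ has degree $O(\Omega)$, so its derivatives of order at most two are bounded by $\Omega^{O(1)}\|\psi^\Omega P\|_{L^2}$. Differentiating $P=\psi^{-\Omega}(\psi^\Omega P)$ gives the claim with $B=\Omega^{O(1)}e^{2\zeta\Omega}$, and $\zeta$ is arbitrary.
\end{proof}

We say that $P$ \emph{vanishes doubly} at $x$ if $P(x)=0$ and $\nabla P(x)=0$.

\begin{definition}\label{def:free}
A finite set $Y\subset\T$ is \emph{$(D,v,\Lambda)$-free} if for every $y\in Y$ there is $P_y\in\TT_D$ that vanishes doubly on $Y\setminus\{y\}$ and satisfies $P_y(y)=e^{\Omega v(y)}$ and $\|P_y\|_v\le\Lambda$.
\end{definition}

Subsets of free sets are free. By Lemma \ref{lem:bern}, the points of a free set with $D\le2\Omega$ are at least $(B\Lambda)^{-1}$ apart.

\begin{lemma}\label{lem:hermite}
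Let $Y$ be $(D,v,\Lambda)$-free, with $D\le2\Omega$ and $|Y|=O(\Omega^d)$.
\begin{enumerate}
\item[(i)] There is a linear map from data $(c_{y,\alpha})_{y\in Y,|\alpha|\le1}$ to polynomials $R\in\TT_{D+1}$ such that $\partial^\alpha R(y)=c_{y,\alpha}$ and $\|R\|_v\le B\Lambda^2\max|c_{y,\alpha}|e^{-\Omega v(y)}$.
\item[(ii)] Let $Q\in\TT_D$ and $\operatorname{dist}(x,Y)\ge r$, where $0<r\le1$. There is $P\in\TT_{D+2}$ that vanishes doubly on $Y$ and satisfies $P(x)=Q(x)$ and $\|P\|_v\le B\Lambda^2r^{-3}\|Q\|_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), put $s_i(z)=\sin(2\pi(z_i-y_i))/2\pi$. The polynomials $P_ys_i$ and $P_y(1-\sum_i s_i\,\partial_iP_y(y)/P_y(y))$ form a Hermite basis up to the factor $e^{\Omega v(y)}$. Their norms are at most $B\Lambda^2$.

For (ii), put $\ell(z)=\sum_i\sin^2\pi(z_i-x_i)\in\TT_1$. On $Y$, the function $1/\ell$ and its gradient are $O(r^{-3})$. Let $R$ interpolate the values and gradients of $Q/\ell$ on $Y$, and take $P=Q-\ell R$.
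\end{proof}

\subsection{Interpolation at almost all nodes}\label{sub:most}
The first lemma is proved in Appendix \ref{app:wronskian}.

\begin{lemma}\label{lem:wronskian}
Let $\zeta>0$ and let $D$ be large. Let $E\subset\TT_D$ be a subspace with $\dim E\ge\zeta D^d$, equipped with the $L^2$ norm. Then for some $x\in\T$ the $d+1$ functionals $P\mapsto\partial^\alpha P(x)$, $|\alpha|\le1$, span a parallelepiped of volume at least $1$ in $E^*$.
\end{lemma}

For $0<r<1$, a \emph{Poisson shift} is a random vector whose coordinates are independent and have the Poisson kernel of radius $r$ as their density.

\begin{lemma}\label{lem:poisson}
Let $S$ be a trigonometric polynomial of degree at most $D$ in each of $N$ variables, and let $\xi$ be a Poisson shift. Then $\E\log|S(x+\xi)|\ge\log|S(x)|-ND\log(1/r)$.
\end{lemma}

\begin{proof}
It suffices to treat $N=1$. With $z=e^{2\pi ix}$, the function $|S|$ is a constant times at most $2D$ factors $|z-b|$. After reflecting zeros in the unit circle, we may assume that $|b|\ge1$. The Poisson average of $\log|z-b|$ is then $\log|rz-b|$, and $|rz-b|^2-r|z-b|^2=(1-r)(|b|^2-r)\ge0$.
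\end{proof}

\begin{proposition}\label{prop:most}
Let $w\in\LL$ and $\MA(w)=f\,dx$, where $f\ge(d+1)\rho$ is bounded. Let $X^+$ consist of $X$ and of $\lfloor\Omega^d\int(f/(d+1)-\rho)\rfloor$ further independent points with density proportional to $f-(d+1)\rho$. For every $\lambda>0$, w.h.p. $X^+$ becomes $(\Omega,w,e^{\lambda\Omega})$-free after at most $\lambda\Omega^d$ points are deleted.
\end{proposition}

\begin{proof}
Equip $\TT_\Omega$ with the norm $\|Pe^{-\Omega w}\|_{L^2}$. For a finite list $Y$, let $V_w(Y)$ be the volume spanned in $\TT_\Omega^*$ by the functionals
\[
P\mapsto e^{-\Omega w(y)}\partial^\alpha P(y),\qquad y\in Y,\ |\alpha|\le1 .
\]
Each of them has norm at most $B$, so
\begin{equation}\label{eq:hadamard}
\log V_w(Y)\le o(\Omega^{d+1})
\end{equation}
uniformly in $Y$. The factor by which $V_w(Y)$ changes when a point $x$ is added is the volume spanned by the functionals at $x$, restricted to the space $E_Y$ of polynomials vanishing doubly on $Y$.

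\smallskip\noindent\emph{Step 1: a greedy configuration.}
Fix $\zeta>0$ and suppose that $\dim E_Y\ge\zeta\Omega^d$. Choose a positive trigonometric polynomial $\psi$ with $|\log\psi+w|\le\zeta$, and apply Lemma \ref{lem:wronskian} to $\psi^\Omega E_Y$. Multiplication by $\psi^\Omega$ distorts norms by at most $e^{\zeta\Omega}$. It acts on $(P(x),\nabla P(x))$ by a triangular matrix with diagonal entries $\psi(x)^\Omega$. Hence some $x$ satisfies $V_w(Y\cup x)\ge e^{-2(d+1)\zeta\Omega}V_w(Y)$. Iterating this and letting $\zeta\to0$ slowly, we obtain lists $X^*$ with
\begin{equation}\label{eq:greedy}
(d+1)|X^*|=(2^d+o(1))\Omega^d,\qquad\log V_w(X^*)\ge-o(\Omega^{d+1}).
\end{equation}

\smallskip\noindent\emph{Step 2: its distribution.}
Let $g\in C(\T)$. The dual norms for $w$ and $w+g$ differ by a factor $e^{O(\Omega)}$, and the functionals of $X^*$ span a subspace of codimension $o(\Omega^d)$. By eigenvalue interlacing, the ratio of the two volume elements on this subspace equals their ratio on all of $\TT_\Omega^*$, up to a factor $e^{o(\Omega^{d+1})}$. Therefore (P3) gives
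\[
\log\frac{V_{w+g}(X^*)}{V_w(X^*)}=\Omega^{d+1}\bigl(\FF(w+g)-\FF(w)+o(1)\bigr)-(d+1)\Omega\sum_{x\in X^*}g(x).
\]
The left side is at most $o(\Omega^{d+1})$, by \eqref{eq:greedy} and by \eqref{eq:hadamard} for $w+g$. So every weak limit $\mu$ of $(d+1)\Omega^{-d}\sum_{x\in X^*}\delta_x$ satisfies $\int g\,d\mu\ge\FF(w+g)-\FF(w)$. Replacing $g$ by $tg$ and letting $t\to0$ from both sides, we get $\mu=f\,dx$.

\smallskip\noindent\emph{Step 3: a random perturbation.}
Let $\tilde X$ be obtained from $X^*$ by independent Poisson shifts of radius $r$. We write $\omega(r)$ for quantities that do not depend on $\Omega$ and tend to zero as $r\to1$. The function $V_w(Y)^2\prod_{y\in Y}e^{2(d+1)\Omega w(y)}$ is a Gram determinant, and hence a trigonometric polynomial of degree at most $2(d+1)\Omega$ in each coordinate of each point. Lemma \ref{lem:poisson} and the continuity of $w$ give
\begin{equation}\label{eq:perturbed}
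\E\log V_w(\tilde X)\ge-(\omega(r)+o(1))\Omega^{d+1}.
\end{equation}

Let $Z\subset\tilde X$ maximize $V_w(Z)e^{\lambda\Omega|Z|/2}$. Comparing $Z$ with $\tilde X$ and using \eqref{eq:hadamard} and \eqref{eq:perturbed}, we find that $\E|\tilde X\setminus Z|\le2\lambda^{-1}(\omega(r)+o(1))\Omega^d$. Also $V_w(Z)\ge e^{-\lambda\Omega/2}V_w(Z\setminus z)$ for each $z\in Z$. By Hadamard's inequality, the functional $e^{-\Omega w(z)}P(z)$ has norm at least $e^{-\lambda\Omega/2}/B$ on $E_{Z\setminus z}$. With Lemma \ref{lem:bern}, this shows that $Z$ is $(\Omega,w,e^{\lambda\Omega})$-free for large $\Omega$.

\smallskip\noindent\emph{Step 4: coupling.}
Partition $\T$ into cubes so small that the laws of the shifts of any two points in one cube are within $1-r$ in total variation. Let $X'$ be a sample of $|X^*|$ independent points with density $2^{-d}f$. By Step 2 and the law of large numbers, its points can be paired with points of $X^*$ in the same cubes, with $o(\Omega^d)$ exceptions. So the Poisson shift of $X'$ can be coupled with $\tilde X$, with an expected number $(\omega(r)+o(1))\Omega^d$ of exceptions.

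The density of a shifted point tends to $2^{-d}f$ in $L^1$ as $r\to1$. Also, a sample with density $2^{-d}f$ can be coupled with $X^+$ up to $o(\Omega^d)$ points, by first drawing the mixture component of each point. Altogether, there is a coupling with $\E|X^+\setminus\tilde X|\le(\omega(r)+o(1))\Omega^d$. The set $X^+\cap Z$ is free. Markov's inequality and $r\to1$ finish the proof.
\end{proof}

\subsection{Interpolation at all nodes}\label{sub:all}
The next lemma is proved in Appendix \ref{app:small}.

\begin{lemma}\label{lem:small}
For every $\delta>0$ there is $\beta\in(0,1)$ such that w.h.p. the nodes are at least $\Omega^{-3}$ apart, and every subset of $X$ with at most $\beta p$ points is $(\delta\Omega,0,e^{\delta\Omega})$-free.
\end{lemma}

\begin{proposition}\label{prop:all}
Let $\kappa>0$ be small and let $v=u_{-2\kappa}$, as in Proposition \ref{prop:profile}. For every $\lambda>0$, w.h.p. $X$ is $((1-\kappa)\Omega,v,e^{\lambda\Omega})$-free.
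\end{proposition}

\begin{proof}
We may assume that $\lambda<\kappa$, and it suffices to obtain the constant $e^{7\lambda\Omega}$. Relative to the bandwidth $\lfloor(1-2\kappa)\Omega\rfloor$, the nodes have intensity $(1-2\kappa)^{-d}\rho$. Apply Proposition \ref{prop:most} at this bandwidth, with $w=u[(1-2\kappa)^{-d}\sigma]$. W.h.p. we get $X=X_0\cup X_1$, where $X_0$ is $((1-2\kappa)\Omega,v,e^{\lambda\Omega})$-free and $|X_1|/p$ is smaller than any prescribed constant. By Lemma \ref{lem:small} we may assume that $X_1$ is $(\lambda\Omega,0,e^{\lambda\Omega})$-free.

Let $x\in X_0$. Lemma \ref{lem:hermite}(ii), with $Y=X_1$, weight $0$ and $Q=1$, gives a polynomial that vanishes doubly on $X_1$ and equals $1$ at $x$. Multiply it by the polynomial $P_x$ belonging to $X_0$.

Now let $y\in X_1$. Choose $\varsigma$ so that $v$ varies by at most $\lambda$ over distances $\varsigma$. W.h.p. every ball of radius $\varsigma$ centered in $\supp\rho$ contains a fixed positive proportion of the nodes. So we may assume that some $x\in X_0$ is within $\varsigma$ of $y$. The translate $Q=e^{\Omega(v(y)-v(x))}P_x(\cdot+x-y)$ satisfies $Q(y)=e^{\Omega v(y)}$ and $\|Q\|_v\le e^{3\lambda\Omega}$. Apply Lemma \ref{lem:hermite}(ii) to $X_0$ and $Q$, and multiply the result by the polynomial $P_y$ belonging to $X_1$.

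In both cases the product has the required value and zeros, degree at most $(1-\kappa)\Omega$, and norm at most $e^{7\lambda\Omega}$.
\end{proof}

\subsection{Local stability}\label{sub:local}
Let $G=\sum b_i\delta_{y_i}$ and $G'=\sum b_i'\delta_{y_i'}$ have $p$ nodes, amplitudes of modulus in $[m,M]$, and $|y_i-y_i'|\le2e^{-4\lambda\Omega}$. For $P\in\TT_\Omega$, Taylor's formula and Lemma \ref{lem:bern} give
\begin{equation}\label{eq:taylor}
\Bigl|\langle G'-G,P\rangle-\sum_i\bigl((b_i'-b_i)P(y_i)+b_i'(y_i'-y_i)\cdot\nabla P(y_i)\bigr)\Bigr|\le B\|P\|_v\max_i|y_i-y_i'|^2e^{\Omega v(y_i)} .
\end{equation}

\begin{lemma}\label{lem:local}
If in addition $\{y_i\}$ is $(\Omega-1,v,e^{\lambda\Omega})$-free and $\Omega$ is large, then
\[
|b_i-b_i'|+|y_i-y_i'|\le e^{3\lambda\Omega}e^{-\Omega v(y_i)}\|G-G'\|_v^*\qquad\text{for all }i.
\]
\end{lemma}

\begin{proof}
Let $A=\max_i(|b_i-b_i'|+|y_i-y_i'|)e^{\Omega v(y_i)}$. Inserting the Hermite basis of Lemma \ref{lem:hermite}(i) into \eqref{eq:taylor}, we get $A\le Be^{2\lambda\Omega}(\|G-G'\|_v^*+e^{-4\lambda\Omega}A)$. The last term is absorbed into the left side.
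\end{proof}

\subsection{Proof of the upper bound}\label{sub:global}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Choose $\kappa>0$ so small that $v=u_{-2\kappa}$ satisfies $\|v-u\|_{C(\T)}\le\delta/2$ and
\[
s\ge\gamma'+9\kappa,\qquad\text{where }\gamma'=\max_\T|v| .
\]
Take $\beta$ from Lemma \ref{lem:small}, applied with $\kappa/2$. Put
\[
\lambda=\min\Bigl(\frac\delta8,\frac{\kappa\beta}{32d}\Bigr),\qquad r=e^{-4\lambda\Omega},\qquad\epsilon_0=e^{-s\Omega}.
\]
Let $U_\Omega$ consist of the signals in $\PP_p$ whose amplitudes have modulus in $[m,M]$ and whose node set is $((1-\kappa)\Omega,v,e^{\lambda\Omega})$-free. Such nodes are at least $e^{-2\lambda\Omega}$ apart, which is much larger than $r$.

Fix a node set $X$ satisfying the conclusions of Proposition \ref{prop:all} and Lemma \ref{lem:small}. Then $F\in U_\Omega$, and only the amplitudes remain random. A \emph{competitor} of $F$ is a signal $G\in U_\Omega$ with $|\widehat F-\widehat G|\le2\epsilon_0$ on the band. Let $S\subset X$ be the set of nodes at distance greater than $r$ from all nodes of $G$. If $S$ is empty, the nodes of $F$ and $G$ are in bijection, and Lemma \ref{lem:local} and \eqref{eq:dual} give the claimed bound. It remains to show that w.h.p. no competitor has $|S|=k\ge1$.

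\smallskip\noindent\emph{Step 1: types.}
Each node in $X\setminus S$ is within $r$ of exactly one node of $G$, and $k$ nodes of $G$ are left over. Fix a partition of $\T$ into $O(r^{-d})$ cubes of diameter at most $r$. The \emph{type} of $G$ consists of $S$ and of the cubes that contain the left-over nodes. There are at most $(Cpr^{-d})^k$ types with $|S|=k$. Two signals of the same type can be labelled so that corresponding nodes are within $2r$.

Fix a type, and fix $S'\subset S$ with $|S'|=\min(k,\lfloor\beta p\rfloor)\ge\beta k/2$. Condition on the amplitudes outside $S'$. Let $\mathcal B\subset[-M,M]^{S'}$ be the set of values of the remaining amplitudes for which a competitor of this type exists.

\smallskip\noindent\emph{Step 2: a gap in $\mathcal B$.}
Take $a,a'\in\mathcal B$, with signals $F,F'$ and competitors $G,G'$, and put
\[
t=\max_{x_j\in S'}|a_j-a_j'|e^{\Omega v(x_j)} .
\]
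By \eqref{eq:dual} we have $\|G-G'\|_v^*\le B(t+\epsilon_0)$. By Lemma \ref{lem:local}, the nodes of $G$ and $G'$ satisfy
\begin{equation}\label{eq:move}
|y_i-y_i'|\le e^{4\lambda\Omega}(t+\epsilon_0)e^{-\Omega v(y_i)} .
\end{equation}

Let $x_j$ attain the maximum in $t$. Apply Lemma \ref{lem:hermite}(ii) to the nodes of $G$, the point $x_j$, and the polynomial $P_{x_j}$ belonging to $X$. The resulting polynomial has norm at most $Be^{15\lambda\Omega}$. Multiply it by the polynomial for $x_j$ belonging to the $(\kappa\Omega/2,0,e^{\kappa\Omega/2})$-free set $S'$. The product $Q\in\TT_\Omega$ vanishes doubly at the nodes of $G$ and on $S'\setminus\{x_j\}$, and it satisfies $Q(x_j)=e^{\Omega v(x_j)}$ and $\|Q\|_v\le e^{2\kappa\Omega}$.

Thus $|\langle F-F',Q\rangle|=t$, while for $\langle G'-G,Q\rangle$ the linear terms in \eqref{eq:taylor} vanish. Using \eqref{eq:dual}, \eqref{eq:taylor} and \eqref{eq:move}, we obtain
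\[
t\le e^{3\kappa\Omega}\bigl(\epsilon_0+e^{\gamma'\Omega}(t+\epsilon_0)^2\bigr).
\]
Put $t_0=e^{4\kappa\Omega}\epsilon_0$ and $t_1=e^{-(\gamma'+4\kappa)\Omega}$. For large $\Omega$, the last inequality shows that
\begin{equation}\label{eq:gap}
t\le t_1\quad\Longrightarrow\quad t\le t_0 .
\end{equation}
By the choice of $\kappa$, we have $t_0/t_1\le e^{-\kappa\Omega}$.

\smallskip\noindent\emph{Step 3: the union bound.}
Tile $\R^{S'}$ by boxes with sides $t_1e^{-\Omega v(x_j)}\le1$. By \eqref{eq:gap}, the set $\mathcal B$ occupies a fraction at most $e^{-\kappa\Omega|S'|}$ of each box. The amplitudes have bounded density, so
\[
\Pr(\mathcal B)\le(Ce^{-\kappa\Omega})^{|S'|}\le e^{-\kappa\beta k\Omega/4}.
\]
Since $r^{-d}\le e^{\kappa\beta\Omega/8}$, the sum over all types is at most $\sum_{k\ge1}(Cpe^{-\kappa\beta\Omega/8})^k$, which tends to zero.
\end{proof}

\section{Lower bounds}\label{sec:lower}

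The main step is a converse to Proposition \ref{prop:all}. It says that a bounded polynomial which is small at the nodes cannot be much larger than $e^{\Omega u}$ anywhere.

\begin{proposition}\label{prop:sampling}
Let $\delta>0$. W.h.p., for every $j$ and every $P\in\TT_\Omega$,
\begin{equation}\label{eq:sampling}
\|P\|_u\le e^{\delta\Omega}\Bigl(\|P\|_0+\max_{i\ne j,\ |\alpha|\le1}|\partial^\alpha P(x_i)|e^{-\Omega u(x_i)}\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Choose $\kappa\in(0,1/4)$ so that $v=u_\kappa$ is within $\delta/4$ of $u$ on $\T$. It suffices to prove \eqref{eq:sampling} with $v$ and $\delta/2$ in place of $u$ and $\delta$.

Let $\lambda>0$ be small and put $\Omega'=\lceil(1+\kappa)\Omega\rceil$. Apply Proposition \ref{prop:most} at bandwidth $\Omega'$, with $w=u[(1+\kappa)^{-d}\sigma]$, and remove $x_j$ from the resulting free set. We obtain a free set $Z$ consisting of nodes $x_i$, $i\ne j$, and of auxiliary points. By Definition \ref{def:profile}, $v$ vanishes at the auxiliary points almost surely. The interpolants of Lemma \ref{lem:hermite}(i) form a subspace $E\subset\TT_{\Omega'+1}$ of codimension $O(\lambda\Omega^d)$, on which
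\begin{equation}\label{eq:onE}
\|R\|_v\le e^{4\lambda\Omega}\max_{z\in Z,\ |\alpha|\le1}|\partial^\alpha R(z)|e^{-\Omega v(z)} .
\end{equation}

Normalize $\|P\|_v=1$. The function $g=\Omega^{-1}\log|P|-v$ is nonpositive and vanishes at some point $y$. By Lemma \ref{lem:poisson} and the continuity of $v$, there is $r<1$, independent of $P$, $\Omega$ and $\lambda$, with $\E g(y+\xi)\ge-\delta/8$. The Poisson kernel is bounded, so Markov's inequality shows that $A=\{g\ge-\delta/4\}$ has measure at least a constant $c>0$.

The form $\int_AQ^2$ on $\TT_{\kappa\Omega}$ has eigenvalues in $[0,1]$, with average $|A|$. So it is at least $\frac c2\|Q\|_{L^2}^2$ on a subspace of dimension at least $\frac c2\dim\TT_{\kappa\Omega}$. If $\lambda$ is small in terms of $c$ and $\kappa$, this subspace contains a $Q$ with $\|Q\|_{L^2}=1$ and $PQ\in E$. Then \eqref{eq:onE} gives
\[
(c/2)^{1/2}e^{-\delta\Omega/4}\le\|PQ\|_v\le Be^{4\lambda\Omega}\max_{z\in Z,\ |\alpha|\le1}|\partial^\alpha P(z)|e^{-\Omega v(z)} .
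\]
The auxiliary points contribute at most $B\|P\|_0$ to the maximum. Taking $\lambda\le\delta/20$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
By symmetry and Markov's inequality, it suffices to show that the assertion for $j=1$ fails with probability $o(1)$. Write $\theta=(a_i,x_i)_{i\le p}$, and let $F_\theta\in\TT_\Omega^*$ be the corresponding signal. Fix one of the $d+1$ coordinates of the first source, and let $e$ be its unit vector.

Let $W$ be the closure of the set of $\theta$ with the following property: for all admissible data, some returned source has this coordinate within $\varrho(x_1)$ of the true value. Every point of $W$ has the same property for all data with error strictly less than $\epsilon$. We must show that $\Pr(W)\to0$. The idea is to move the first source, and to hide the movement by adjusting the other sources and the noise.

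\smallskip\noindent\emph{Step 1: cells.}
Put $\lambda=\delta/13$ and $r=1/\lceil e^{4\lambda\Omega}\rceil$, and divide the parameter space into cubic cells of side $r$. The densities have bounded variation. So making the law of $\theta$ uniform on each cell changes it by $O(pr)=o(1)$ in total variation. By Proposition \ref{prop:sampling}, it suffices to consider a cell $\mathcal C$ containing a point $\theta^0$ that satisfies \eqref{eq:sampling} with $\lambda$ in place of $\delta$, and has $m\le|a_i^0|\le M$. We show that $|W\cap\mathcal C|=o(|\mathcal C|)$, uniformly over such cells.

Let $\mathcal C^+$ be the $r^2$-neighborhood of $\mathcal C$ in the maximum norm. Then $|\mathcal C^+|=(1+o(1))|\mathcal C|$. Give parameter increments $\eta=(\eta_i)_{i\le p}$ the norm $\max_i|\eta_i|e^{\Omega u(x_i^0)}$, and give $\TT_\Omega^*$ the norm $\|\cdot\|_u^*$. By Lemma \ref{lem:bern}, the derivative $J(\theta)$ of $\theta\mapsto F_\theta$ satisfies
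\begin{equation}\label{eq:J}
\|J(\theta)\|\le B,\qquad\|J(\theta)-J(\theta^0)\|\le Br\qquad(\theta\in\mathcal C^+).
\end{equation}

Up to factors $B$, inequality \eqref{eq:sampling} is a lower bound for a linear map between Euclidean spaces. The adjoint map therefore has a correspondingly bounded right inverse. This gives linear maps $\mathcal R$ and $\mathcal N$ such that, for all $\Lambda\in\TT_\Omega^*$,
\[
\Lambda=J(\theta^0)\mathcal R\Lambda+\mathcal N\Lambda,\qquad(\mathcal R\Lambda)_1=0,\qquad\|\mathcal R\Lambda\|+\|\mathcal N\Lambda\|_0^*\le e^{2\lambda\Omega}\|\Lambda\|_u^* .
\]

\smallskip\noindent\emph{Step 2: hidden movements.}
Put $t=\min(\epsilon,e^{-\gamma\Omega})e^{-12\lambda\Omega}$. For $\theta\in\mathcal C$ and $\tau\in\R$ with $\|\tau e\|\le t$, consider the map
\[
\Lambda\longmapsto\Lambda-\bigl(F_{\theta+\tau e+\mathcal R\Lambda}-F_\theta+\mathcal N\Lambda\bigr)
\]
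on the ball $\|\Lambda\|_u^*\le te^{\lambda\Omega}$. The parameters move by at most $2te^{(3\lambda+\gamma)\Omega}\le r^2$, so they stay in $\mathcal C^+$. By \eqref{eq:J}, the value at $0$ has norm at most $Bt$, and the derivative $(J(\theta^0)-J)\mathcal R$ has norm at most $e^{-\lambda\Omega}$. So the map has a unique fixed point $\Lambda(\theta)$. Put
\[
T_\tau\theta=\theta+\tau e+\mathcal R\Lambda(\theta).
\]
Then $\|F_{T_\tau\theta}-F_\theta\|_0^*\le te^{3\lambda\Omega}<\epsilon$. Differentiating the fixed point equation and using \eqref{eq:J}, we get $\|DT_\tau-I\|\le e^{-\lambda\Omega}$. Hence $T_\tau:\mathcal C\to\mathcal C^+$ is injective, and its Jacobian determinant is at least $(1-e^{-\lambda\Omega})^{(d+1)p}=1-o(1)$.

\smallskip\noindent\emph{Step 3: counting.}
Put $\varrho_0=te^{-\Omega u(x_1^0)}/(3p^2)$. For large $\Omega$ we have $\varrho(x_1)\le\varrho_0$ on $\mathcal C$. Consider the $p^2$ shifts $\tau=3\varrho_0l$, where $1\le l\le p^2$. Suppose that a point $\theta^*$ lies in $T_\tau(W\cap\mathcal C)$ for $p+1$ of them. By \eqref{eq:dual}, the exact data of $\theta^*$ are data with error less than $\epsilon$ for all $p+1$ preimages. The chosen coordinates of these preimages are at least $3\varrho_0$ apart, so the algorithm must return at least $p+1$ sources. This is impossible. Therefore $(1-o(1))p^2|W\cap\mathcal C|\le p|\mathcal C^+|$, as required.
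\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vander}]
Repeat the proofs of Propositions \ref{prop:most}, \ref{prop:all} and \ref{prop:sampling} with values only. That is, use simple zeros in Definition \ref{def:free}, keep only $\alpha=0$, and replace $d+1$ by $1$ in the number of conditions per node. Lemma \ref{lem:wronskian} is replaced by the fact that the reproducing kernel of $E$ has mean $\dim E$ on the diagonal. The other steps are unchanged.

Let $u=u[\rho]$, and let $L_j$ be the least uniform norm of a polynomial $P\in\TT_\Omega$ with $P(x_i)=\delta_{ij}$ for all $i$. Propositions \ref{prop:all} and \ref{prop:sampling} show that, for each $\delta>0$, w.h.p.
\[
e^{(|u(x_j)|-\delta)\Omega}\le L_j\le e^{(|u(x_j)|+\delta)\Omega}\qquad\text{for all }j.
\]
The interpolants of least $L^2$ norm are the columns of the pseudoinverse of the evaluation map. So $1/\sigma_{\min}(V_\Omega)$ equals $\max_jL_j$ up to a factor $\Omega^{O(1)}$. Finally, $\max_j|u(x_j)|\to\gamma[\rho]$ in probability.
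\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:wronskian}}\label{app:wronskian}

Suppose that the lemma fails along a sequence $D\to\infty$. Fix an integer $\ell$, and put $k=20d\ell$ and $q=(k+1)^{d-1}$. We take $\ell$ so large that
\[
\zeta\ell^d>q+3^d4^{-k}\ell^d+1 .
\]
Let $K_E$ be the sum of the squares of an orthonormal basis of $E$. By averaging, some cube $I$ of side $\ell/D$ satisfies $\int_IK_E\ge\zeta\ell^d$. Let $x_0$ be its center. For $P\in E$ of norm one, put $g(t)=D^{-d/2}P(x_0+t/D)$. Then $|\partial^\alpha g|\le3^{d/2}(2\pi)^{|\alpha|}$ on $\R^d$. On $[-\ell/2,\ell/2]^d$, the function $g$ therefore differs from its Taylor polynomial of degree $k$ at $0$ by at most
\[
3^{d/2}(\pi d\ell)^{k+1}/(k+1)!\le3^{d/2}2^{-k}.
\]

Consider the linear map that sends $P\in E$ to this Taylor polynomial. Its $(q+1)$-th singular value stays bounded away from zero. Otherwise, along a subsequence, the map would have norm $o(1)$ on a subspace $E'$ of codimension at most $q$, and then
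\[
\int_IK_E\le q+\int_IK_{E'}\le q+3^d4^{-k}\ell^d+o(1),
\]
contrary to the choice of $\ell$.

Take the first $q+1$ singular vectors. By Montel's theorem, their rescalings converge along a subsequence to entire functions with linearly independent Taylor polynomials of degree $k$. Order the monomials by degree and then lexicographically. By Gaussian elimination, the span of the limits contains $q+1$ functions with distinct lowest monomials $t^\alpha$, $|\alpha|\le k$. An affine hyperplane contains at most $q$ points of $\{0,\dots,k\}^d$. So $d+1$ of the functions, say $g_0,\dots,g_d$, have affinely independent exponents $\alpha_0,\dots,\alpha_d$. The lowest term of $\det(g_i,t_1\partial_1g_i,\dots,t_d\partial_dg_i)_i$ is a nonzero multiple of $\det(1,\alpha_i)_i\,t^{\alpha_0+\dots+\alpha_d}$. Hence $\det(g_i,\nabla g_i)_i$ is not identically zero on $\R^d$.

On the other hand, we assumed that $|\det(P_i(x),\nabla P_i(x))_i|<1$ for all $x$ and all orthonormal $P_0,\dots,P_d\in E$. After rescaling, these determinants tend to zero uniformly. By multilinearity $\det(g_i,\nabla g_i)_i\equiv0$, a contradiction.\qed

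\section{Proof of Lemma \ref{lem:small}}\label{app:small}

The probability that two nodes are closer than $\Omega^{-3}$ is $O(p^2\Omega^{-3d})=o(1)$.

The Tur\'an--Nazarov inequality \cite{Naz}, applied to one coordinate at a time, gives $|\{|P|\le t\|P\|_0\}|\le Ct^{1/(2dD)}$ for nonzero $P\in\TT_D$. Consider integers $D\ge1$ with $n_D:=(2D+1)^d\le p/2$. There are numbers $\tau_D\le CD\log(ep/n_D)$ such that
\[
\Pr\bigl(|P(x_1)|\le e^{-\tau_D}\bigr)\le(n_D/ep)^4\qquad\text{whenever }P\in\TT_D,\ \|P\|_{L^2}=1 .
\]
For each set $Y$ with fewer than $n_D$ points, select measurably a polynomial $P_{Y,D}\in\TT_D$ of $L^2$ norm one that vanishes on $Y$. Consider the event that, for some $D$ and some $Y\subset X$ with $|Y|<n_D$, there are $n_D$ further nodes at which $|P_{Y,D}|\le e^{-\tau_D}$. By independence, its probability is at most
\[
\sum_D(ep/n_D)^{2n_D}(n_D/ep)^{4n_D}=o(1).
\]
We assume that this event does not occur.

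Let $S\subset X$ with $|S|\ge2n_D$. Choose $Y\subset S$ maximizing $e^{\tau_D|Y|}$ times the volume spanned in $\TT_D^*$ by the evaluations at the points of $Y$, with respect to the $L^2$ norm. If $|Y|<n_D$, then maximality gives $|P_{Y,D}|\le e^{-\tau_D}$ on $S\setminus Y$, which we have excluded. So $|Y|=n_D$. Maximality also shows that the Lagrange polynomials of $Y$ have $L^2$ norm at most $e^{\tau_D}$. Their squares show that $Y$ is $(2D,0,n_De^{2\tau_D})$-free.

Now let $|S|\le\beta p$. Remove such a subset $Y$ with the largest possible $D$, and repeat. Each step removes a proportion at least $2^{-d-1}$ of the remaining points, until fewer than $2\cdot3^d$ are left. This splits $S$ into $O(\log\Omega)$ free sets, of degrees $2D_l$, and a bounded number of singletons. Summing geometric series gives
\[
\sum_lD_l\le C\beta^{1/d}\Omega,\qquad\sum_l\tau_{D_l}\le C\beta^{1/d}\log(e/\beta)\,\Omega .
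\]
For $x\in S$, take the polynomial $P_x$ of its own piece. For every other piece, multiply it by the polynomial of Lemma \ref{lem:hermite}(ii) with $v=0$, $Q=1$ and $r=\Omega^{-3}$. The product vanishes doubly on $S\setminus\{x\}$ and equals $1$ at $x$. Its degree is at most $2\sum D_l+O(\log\Omega)$, and its uniform norm is at most $\exp(4\sum\tau_{D_l}+O(\log^2\Omega))$. A small $\beta$ gives the lemma.\qed

\section{Proof of Theorem \ref{thm:cluster}}

Let $K=[-h/2,h/2]^d$, so that $\sigma=\nu^dh^{-d}/d!$ on $K$. The ratio $\nu/h$ is a constant multiple of $\SRF$. Constants in this appendix depend only on $d$.

\smallskip\noindent\emph{Lower bound.}
By Proposition \ref{prop:profile}, $-\gamma\le u\le2\pi d\nu$ on the polydisc of radius $\nu$ about $0$. The Bedford--Taylor capacity of the polydisc of radius $h$ relative to this polydisc is $(\log(\nu/h))^{-d}$; see \cite{GZ}. Therefore
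\[
\nu^d\le\int_K(dd^cu)^d\le\Bigl(\frac{\gamma+2\pi d\nu}{\log(\nu/h)}\Bigr)^d,
\]
which gives $\gamma\ge\nu(\log(\nu/h)-2\pi d)$.

\smallskip\noindent\emph{Upper bound.}
By \cite[Theorem 1.1]{Vu} on $\mathbb P^d$, there is a continuous plurisubharmonic function $w$ on $\C^d$ such that $w-\log^+|z|$ is bounded and $(dd^cw)^d$ is the uniform probability measure on $[-\frac12,\frac12]^d$. Put $q=\lfloor1/(2\nu)\rfloor$, so that $qh\asymp1/\SRF$ is small. Define
\[
\Psi(z)=\Bigl(\frac{\sin2\pi qz_i}{2\pi qh}\Bigr)_{i\le d},\qquad\nu'=\frac{\nu}{\cos^2\pi qh},\qquad v=\nu'\bigl(w\circ\Psi-\max_\T w\circ\Psi\bigr).
\]
Then $v\le0$ on $\T$. Since $q\nu'\le1$, the function $v-H$ is bounded above. The map $\Psi$ is biholomorphic near $K$ and sends $K$ into $[-\frac12,\frac12]^d$, with Jacobian at least $(\cos(\pi qh)/h)^d$ on $K$. Hence $\MA(v)\ge(1+c)\sigma\,dx$ for some $c>0$.

Apply the comparison principle to $u$ and $\max(v,H-\gamma)$, and let $O=\{u<v\}$. On $O\cap\T$ we have $u<0$, so $\MA(u)=\sigma\,dx$ on $O$. We obtain $(1+c)\int_{O\cap\T}\sigma\le\int_{O\cap\T}\sigma$. By continuity, $v\le u$ on $K$. Finally, $w\circ\Psi\ge-C$ on $K$, and $w\circ\Psi\le\log(1/qh)+C$ on $\T$. Therefore
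\[
\gamma\le\nu'\bigl(\log(1/qh)+2C\bigr)\le\nu(\log\SRF+C_d).\qed
\]

\end{document}
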